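\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\K}{\mathbb K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\dd}{\mathrm d}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title[Differential Independence of Local Conjugacies]{Differential Independence of Local Conjugacies in Polynomial Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\psi_1,\ldots,\psi_n$ be the local conjugacies at infinity of polynomials none of which is conjugate to a power map or to $\pm$ a Chebyshev polynomial. We prove the Ax--Schanuel inequality for the $\psi_i$ together with all their derivatives. The polynomials, their degrees and the analytic arguments are arbitrary. The only exceptions come from preperiodic curves in two coordinates. In particular, Nguyen's criterion for algebraic independence holds with no condition on the degrees, for all derivatives, and for all differentially algebraic arguments.
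\end{abstract}
\maketitle

\section{Introduction and Main Results}

Fix an algebraically closed field $K$ of characteristic zero. Every $f\in K[t]$ of degree $d\geq2$ has a \emph{local conjugacy}, that is, a series $\psi_f\in K((1/t))$ with a simple pole at infinity such that
$$\psi_f(t^d)=f(\psi_f(t)).$$
We choose one. Its inverse $\phi_f$ is the B\"ottcher coordinate. One calls $f$ \emph{disintegrated} if it is conjugate neither to $t^d$ nor to $\pm C_d$, where $C_d$ is the Chebyshev polynomial. Becker and Bergweiler showed that $\psi_f$ is then transcendental \cite{BB93}, and even satisfies no algebraic differential equation \cite{BB95}.

Nguyen \cite[Theorems 1.2 and 1.3]{Ngu} considered disintegrated $f_1,\ldots,f_n$ and monomials $u_i=\zeta_it^{m_i}$, with $\zeta_i$ a root of unity of order prime to $\deg f_i$. He assumed that $n=2$ or that the degrees have a common power. He proved that the $\psi_{f_i}(u_i)$ are algebraically dependent over $K(t)$ for some such $u_i$ exactly when iterates of two of the $f_i$ are \emph{semi-conjugate to a common polynomial}. This means that $f_i^a\circ\pi=\pi\circ h$ and $f_j^b\circ\rho=\rho\circ h$ for some $a,b\geq1$ and non-constant polynomials $\pi,\rho,h$. He expected the condition on the degrees to be superfluous.

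For $n=2$, Pakovich \cite{Pak} described the relations, and Schmidt \cite{Sch} and Saleh--Yap \cite{SY} treated constants that are not roots of unity. Saleh \cite{Sal} conjectured an Ax--Schanuel inequality for a single polynomial. He proved it when the Julia set is disconnected and the arguments parametrize an algebraic variety. These results on several functions do not involve derivatives. We include all derivatives and allow arbitrary arguments.

\begin{definition}
An irreducible plane curve is \emph{special for $(f,g)$} if it dominates both axes and is preperiodic under $(f^a,g^b)$ for some $a,b\geq1$.
\end{definition}

\begin{theorem}\label{thm:main1}
Let $f_1,\ldots,f_n\in\C[t]$ be disintegrated, not necessarily distinct, and write $\psi_i=\psi_{f_i}$. Let $u_1,\ldots,u_n$ be non-constant holomorphic functions on a connected complex manifold, with values in a neighborhood of infinity where the $\psi_i$ converge and are injective. Assume that no pair $(\psi_i(u_i),\psi_j(u_j))$ with $i\neq j$ lies on a special curve for $(f_i,f_j)$. Then for every $m\geq0$,
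$$\trdeg_\C\C\bigl(u_i,\psi_i(u_i),\psi_i'(u_i),\ldots,\psi_i^{(m)}(u_i):1\leq i\leq n\bigr)\geq n(m+1)+\rank(u),$$
where $\rank(u)$ is the generic rank of $(u_1,\ldots,u_n)$.
\end{theorem}

Equality holds when the $u_i$ are algebraic functions, and the assumption on pairs is necessary (Remark \ref{rem:sharp}). The case $m=0$, $f_1=\cdots=f_n$ is the inequality conjectured in \cite{Sal}. For formal series we obtain the following form of Nguyen's criterion.

\begin{theorem}\label{thm:main2}
Let $f_1,\ldots,f_n\in K[t]$ be disintegrated, of arbitrary degrees. Let $\mathcal D\subset K((1/t))$ be the field of series that are differentially algebraic over $K(t)$, and let $u_1,\ldots,u_n\in\mathcal D$ have poles at infinity. The series $\psi_{f_i}^{(k)}(u_i)$, for $1\leq i\leq n$ and $k\geq0$, are algebraically dependent over $\mathcal D$ if and only if some pair $(\psi_{f_i}(u_i),\psi_{f_j}(u_j))$, $i\ne j$, lies on a special curve for $(f_i,f_j)$. This happens for some choice of the $u_i$ if and only if iterates of two of the $f_i$ are semi-conjugate to a common polynomial.
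\end{theorem}

We also answer \cite[Question 6.2(a)]{Ngu}.

\begin{cor}\label{cor:phi}
The B\"ottcher coordinates of disintegrated $f_1,\ldots,f_n\in\C[t]$ and all their derivatives are algebraically independent over $\C(t)$ if and only if the Julia sets are pairwise distinct. Otherwise two of the coordinates are proportional.
\end{cor}

For general arguments there is no functional equation, so a relation does not give an invariant variety as it does in \cite{Ngu}. Instead, a counterexample gives a linear differential relation on an analytic curve in the product of the basins of infinity. We follow Brownian motion on this curve towards the Julia sets. Near a random point, each coordinate is described by a long inverse branch, and these branches are too varied to satisfy an algebraic condition. Using derivations of a non-archimedean field, we turn this into many solutions of the linear relation. This forces two coordinates to lie on a special curve.

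The use of K\"ahler differentials and Lie derivatives is due to Ax \cite{Ax}, and Lemma \ref{lem:elim} is Abel's elimination method. For Brownian motion as a form of Nevanlinna theory, see \cite{Car}. Lemma \ref{lem:dense} is akin to Casale's theorem on Galois envelopes \cite{Cas}, and Lemma \ref{lem:count} to the decay estimates of \cite{KLW}. Section \ref{sec:sym} adapts the rescaling arguments of Levin \cite{Lev} and Ji--Xie \cite{JX}. Bounded derivations are studied in \cite{Tem}.

Section \ref{sec:special} treats special curves, and Section \ref{sec:forms} reduces Theorem \ref{thm:main1} to a statement on differential forms. Sections \ref{sec:branches}--\ref{sec:random} prepare its proof, which ends in Section \ref{sec:proof}. We then deduce the other results and close with an example and some questions.

\section{Constructing Algebraic Dependence Relations}\label{sec:special}

For $f\in\C[t]$ of degree $d\geq2$, let $\Omega_f\subset\C$ be the basin of infinity, $J_f$ the Julia set, $G_f$ the Green function and $\mu_f$ the harmonic measure at infinity. The function $\eta_f=2\,\partial G_f/\partial y$ is holomorphic on $\Omega_f$ and equals $\phi_f'/\phi_f$ near infinity. We drop the subscript $f$ when it is clear, and write $j$ for the subscript $f_j$.

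We use the following classical facts freely. The map $f$ multiplies $G$, $\eta\,dy$ and $\mu$ by $d$ under pull-back. The measure $\mu$ is exact and has positive Lyapunov exponent. The set $J$ is uniformly perfect, $G$ is H\"older continuous, and $\mu(\D(x,r))\leq Cr^\alpha$ for some $\alpha>0$.

If $y=\psi(u)$, then $\psi'(u)=1/(u\eta(y))$, and so
\begin{equation}\label{eq:field}
\C\bigl(u,\psi^{(k)}(u):k\leq m\bigr)=\C\bigl(u,y,\eta^{(k)}(y):k<m\bigr).
\end{equation}

\begin{lemma}\label{lem:special}
Let $f,g\in\C[t]$ be disintegrated.
\begin{itemize}
\item[(a)] If $\sigma$ is univalent on a disc meeting $J_f$ and $\sigma^*\mu_g$ is proportional to $\mu_f$ there, then the graph of $\sigma$ lies on a special curve.
\item[(b)] An irreducible curve dominating both axes is special if and only if $G_g(y')=\alpha G_f(y)$ on it for some $\alpha>0$. In that case iterates of $f$ and $g$ are semi-conjugate to a common polynomial.
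\item[(c)] The affine maps $\ell$ preserving $J_f$ form a finite group, of order $q$ say, and the constants $(\phi\circ\ell)/\phi$ are the $q$th roots of unity. There is a polynomial $h$ with $J_h=J_f$ such that every special curve for $(h,h)$ lies in some curve $h^a(y')=\ell(h^b(y))$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is the holomorphic case of the first main theorem of \cite{JX}, for the measures of maximal entropy.

By \cite[Proposition 2.34]{MS}, a curve that dominates both axes and is invariant under $(f^a,g^b)$ is parametrized by polynomials $(\pi,\rho)$ with $f^a\circ\pi=\pi\circ h$ and $g^b\circ\rho=\rho\circ h$. Since $G_f\circ\pi=(\deg\pi)G_h$, this gives one direction of (b) and its last assertion. The other direction follows from (a).

By \cite{SS}, the group in (c) is as stated, and there is an $h$ such that the polynomials with Julia set $J_f$ have the form $\ell\circ h^e$. Invariance under $(h^a,h^b)$ forces $a=b$. By \cite[Theorem 6.24]{MS}, an invariant curve is then the graph, over one of the axes, of a polynomial commuting with an iterate of $h$. This gives (c).
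\end{proof}

By (b), the components of a composite of special correspondences are special.

\begin{remark}\label{rem:sharp}
On a special curve, $\eta_g(y')\,dy'=\alpha\eta_f(y)\,dy$. So if some pair in Theorem \ref{thm:main1} lies on one, \eqref{eq:field} bounds the transcendence degree by $(n-1)(m+2)+1$. The inequality then fails for large $m$.
\end{remark}

\section{Reduction to Differential Forms}\label{sec:forms}

Let $f_1,\ldots,f_n\in\C[t]$ be disintegrated, and let $y_j:X\to\Omega_j$ be non-constant holomorphic functions on a ball $X$. Let $z_j$ be a primitive of $\eta_j(y_j)\,dy_j$, and let $\cM$ be the field of meromorphic functions on $X$. In the module of K\"ahler differentials of $\cM/\C$, with differential $\dd$, put
$$\theta_{j,0}=\dd z_j-\eta_j(y_j)\,\dd y_j,\qquad
\theta_{j,k}=\dd\bigl(\eta_j^{(k-1)}(y_j)\bigr)-\eta_j^{(k)}(y_j)\,\dd y_j\quad(k\geq1).$$
Linear dependence of K\"ahler differentials is unaffected by field extensions.

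\begin{proposition}\label{prop:forms}
If no pair $(y_i,y_j)$ with $i\neq j$ lies on a special curve, the forms $\theta_{j,k}$ with $k\geq1$ are linearly independent.
\end{proposition}

Let $D$ be a derivation of $\cM/\C$ with all $\theta_{j,0}(D)\in\C$ and $\theta_{j,k}(D)=0$ for $k\geq1$, for instance a vector field. A direct computation of the Lie derivative gives
\begin{equation}\label{eq:lie}
\mathcal L_D\theta_{j,k}=D(y_j)\,\theta_{j,k+1}.
\end{equation}
Differentiate a relation among the $\theta_{j,k}$, $k\geq0$, repeatedly along a general vector field. The resulting relations have increasing orders, so a combination of them is a non-trivial relation with $k\geq1$ only, and with no new index $j$.

\begin{proof}[Proposition \ref{prop:forms} implies Theorem \ref{thm:main1}]
Put $y_j=\psi_j(u_j)$. The preceding argument also applies with $\theta_{j,0}$ replaced by $\dd u_j/u_j-\eta_j(y_j)\dd y_j$. So these forms and the $\theta_{j,k}$ with $1\leq k\leq m$ are $n(m+1)$ independent forms. They vanish on vector fields, while the restrictions of the $\dd y_j$ to vector fields have rank $\rank(u)$. By \eqref{eq:field}, all these forms are spanned by differentials of elements of the field in the theorem.
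\end{proof}

\begin{lemma}\label{lem:elim}
Let $\nabla$ be an additive operator on a vector space, satisfying the Leibniz rule for a derivation of the scalars. Suppose $\nabla\omega_{j,k}=c_j\omega_{j,k+1}$ and $c_{j_0}\neq0=c_{j_1}$. If a linear relation among the $\omega_{j,k}$ with $k\leq p$ involves the index $j_0$, then there is one with $k\leq2p+1$ that involves $j_0$, but neither $j_1$ nor any new index.
\end{lemma}

\begin{proof}
Apply $\nabla^l$ for $0\leq l\leq p+1$. The $j_1$-components stay in a space of dimension $p+1$, while the $j_0$-components have distinct orders.
\end{proof}

From now until the end of Section \ref{sec:proof}, we consider a counterexample to Proposition \ref{prop:forms} with $n$ minimal. Every non-trivial relation among the $\theta_{j,k}$ then involves every index.

Suppose we replace $(f_j,y_j)$ by $(g,y')$, where $(y_j,y')$ lies on a special curve for $(f_j,g)$. This multiplies $\theta_{j,0}$ by a constant and preserves the span of the $\theta_{j,k}$. After shrinking $X$, we may therefore assume:
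\begin{itemize}
\item[(N1)] Each $f_j$ is a polynomial $h$ as in Lemma \ref{lem:special}(c), and $f_i=f_j$ whenever there is a special curve for $(f_i,f_j)$.
\item[(N2)] If $f_i=f_j$ and $dz_j=d_j^e\,dz_i$ with $e\in\mathbb Z$, then $e=0$.
\item[(N3)] The $y_j$ take values near infinity.
\end{itemize}

Let $F=\C(y_j,\eta_j^{(k)}(y_j):j\leq n,\ k\geq0)$. Let $V$ be the smallest closed analytic subset of $\prod\Omega_j$ containing the image of $X$. It is irreducible and gives the same field $F$. If $\dim V\geq2$, some local vector field on $V$ kills $y_1$ but not every $y_j$, and Lemma \ref{lem:elim} contradicts minimality. So $V$ is a curve. Let $U$ be its normalization, and take $X$ to be a small disc in $U$.

Let a vector field $\partial$ on $X$ act on forms by the Lie derivative. By \eqref{eq:lie}, a relation with $k\geq1$ can be written as
\begin{equation}\label{eq:rel}
\sum_jL_j\theta_{j,0}=0,\qquad L_j=\sum_{k=1}^pa_{j,k}(d/dy_j)^k\neq0,\qquad a_{j,k}\in F.
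\end{equation}
A \emph{block} is a class for the equivalence relation ``$f_i=f_j$ and $dz_i=dz_j$''. A subset $I$ of a block is \emph{null} if $\sum_{j\in I}L_j=0$.

\begin{lemma}\label{lem:null}
\begin{itemize}
\item[(a)] A non-empty null set is a whole block.
\item[(b)] Let $\mathcal N$ be a set of null blocks, possibly empty. Let $F_{\mathcal N}$ be generated over $\C$ by all $y_j$, by the $\eta_j^{(k)}(y_j)$ for $j$ outside these blocks, and by the $d^ky_j/dy_i^k$ for $i,j$ in one of these blocks. Then $F_{\mathcal N}$ contains every $dy_j/dy_i$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By minimality, the first component embeds the module of all relations $\sum L_j\theta_{j,0}=0$ in $\cM[\partial]$. So two non-zero relations have a common non-zero left multiple, and a null set $I$ is null for every relation. Hence there is a derivation $D$ with $\theta_{j,0}(D)=1$ for $j\in I$ and all other $\theta_{j,k}(D)=0$. Subtracting a multiple of $\partial$, we may assume that $Dz_j=0$ on the block. On the block, $Dy_j\neq0$ exactly when $j\in I$. Now \eqref{eq:lie}, Lemma \ref{lem:elim} and minimality give (a).

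(b) Choose a base index $i$ in each block of $\mathcal N$. For the other $j$ in that block, put
$$\omega_{j,k}=\dd(d^ky_j/dy_i^k)-(d^{k+1}y_j/dy_i^{k+1})\,\dd y_i\qquad(k\geq0).$$
Then $\theta_{i,0}-\theta_{j,0}=\eta_j(y_j)\omega_{j,0}$. So \eqref{eq:rel} is a relation among these forms and the $\theta_{j,k}$, $k\geq1$, with $j$ outside the blocks of $\mathcal N$. All of them are defined over $F_{\mathcal N}$.

A derivation killing them satisfies the analogue of \eqref{eq:lie}. By Lemma \ref{lem:elim} and minimality, it kills all the $y_j$ or none of them. These derivations of $F_{\mathcal N}$ thus form a line, which is defined over $F_{\mathcal N}$ and contains $\partial$.
\end{proof}

Choose a countable field $k_0\subset\C$ over which \eqref{eq:rel} and the expressions given by (b) are defined. Then $F_0=k_0(y_j,\eta_j^{(k)}(y_j))$ is countable and stable under $d/dy_1$, and \eqref{eq:rel} holds in the differentials of $F_0/k_0$.

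\section{Inverse Branches}\label{sec:branches}

In this section and the next, $f$ is disintegrated of degree $d$. A \emph{branch of level $k$} is a univalent branch of $f^{-k}$. Fix $\lambda_0>1$ bounding $|f'|$ on a large disc that contains its own preimage.

Choose a backward orbit of a point of a disc $\Delta$ at random, counting preimages with multiplicity. Each branch of level $k$ on $\Delta$ is followed with probability $d^{-k}$. These branches have disjoint images, so fewer than $d$ images contain a critical value. Hence, as in \cite{Lyu}, univalence on $\Delta$ is first lost at step $k+1$ with probability at most $d^{1-k}$. This probability is zero if $\Delta$ misses $f^{k+1}(\mathrm{Crit}f)$.

Fix a disc $\Delta^*$ centered on $J$ on which univalence is ever lost with probability at most $1/2$. Let $\Delta_*=\frac14\Delta^*$ be the concentric disc. On a disc meeting $J$, branches shrink locally uniformly as the level grows. Almost every backward orbit visits every disc meeting $J$ infinitely often. So the semigroup $\cS$ of branches $\Delta^*\to\Delta_*$ contains elements with different fixed points.

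Call $\rho<1$ an \emph{$R$-regular scale} at $\xi\in J$ if, for some exponent $a\leq R(1+|\log\rho|)$, the map $f^a$ is univalent on $\D(\xi,\rho)$ and $R^{-1}\leq\rho|(f^a)'(\xi)|\leq R$.

\begin{lemma}\label{lem:regular}
For $\mu$-almost every $\xi$, the upper density of the integers $i$ for which $e^{-i}$ is not $R$-regular tends to $0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Almost every backward orbit is univalent on some disc. Apply the ergodic theorem to the natural extension. For all $a$ outside a set whose density tends to $0$ with $r$, the branch sending $f^a(\xi)$ to $\xi$ exists on $\D(f^a(\xi),r)$. Also $a^{-1}\log|(f^a)'(\xi)|\to\chi>0$.

Given $i$, take the first $a$ with $|(f^a)'(\xi)|\geq re^i/(4\lambda_0)$. Then $a\sim i/\chi$, and each $a$ arises from boundedly many $i$. Koebe's theorem finishes the proof.
\end{proof}

Fix $m$ and write $j_wg=(g^{(i)}(w)/g'(w))_{2\leq i\leq m}\in\C^{m-1}$. Let $|Q|$ be the largest modulus of a coefficient of a polynomial $Q$.

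\begin{lemma}\label{lem:dense}
Given $p$, there are $c>0$ and a finite set $\cS_0\subset\cS$ with the following property. For every $w\in\frac12\Delta_*$ and every $Q$ of degree at most $p$, some $h\in\cS_0$ satisfies $|Q(j_w(u\circ h))|\geq c|Q|$ for all univalent $u$ on $\Delta^*$.
\end{lemma}

\begin{proof}
Each $h\in\cS$ has a Koenigs function $H_h$, univalent on $\Delta^*$, with $H_h\circ h=\lambda_hH_h$. The vector fields $(H_h/H_h')\partial_y$ have no common zero. Let $\mathfrak g$ be the Lie algebra that they generate.

Suppose $\dim\mathfrak g\leq3$. Then the dimension is $2$ or $3$, and by Lie's classification $\mathfrak g$ preserves a unique projective structure on $\Delta^*$. Near its zero, $(H_h/H_h')\partial_y$ preserves only the structure given by $H_h$. So any two $H_h$ differ by a M\"obius map. This map is affine, because the Poincar\'e functions $H_h^{-1}$ extend to transcendental entire functions.

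Thus all of $\cS$ is affine in one coordinate $P^{-1}$. If $h,h'$ have different fixed points, then $hh'$ and $h'h$ have the same level and differ by a non-zero translation. So $P$ is periodic. By Ritt's theorem \cite{Ritt}, this is impossible for a disintegrated polynomial.

Hence $\dim\mathfrak g\geq4$. Taking brackets, we find elements of $\mathfrak g$ with every order of vanishing at any given $w\in\Delta_*$.

Fix $h_0\in\cS$, put $H=H_{h_0}$, and suppose $Q(j_w(H\circ h))=0$ for all $h\in\cS$. The sets $H_h(\Delta_*)$ are convex, since $1/4<2-\sqrt3$. So $h_{[x]}=H_h^{-1}(xH_h)$ maps $\Delta_*$ into itself for $0\leq x\leq1$. The function
$$Q\bigl(j_w(H\circ h_{1,[x_1]}\circ\cdots\circ h_{l,[x_l]})\bigr)$$
is holomorphic near $[0,1]^l$. It vanishes when the $x_i$ are high powers of the $\lambda_{h_i}$, so it vanishes identically.

Differentiate at $(1,\ldots,1)$. We find that the function $\gamma\mapsto Q(j_w(H\circ\gamma))$ on invertible $m$-jets is killed at the identity by all products of prolonged elements of $\mathfrak g$. These elements span the tangent space there, so $Q=0$.

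Finally, $j_w(u\circ h_0^k\circ h)\to j_w(H\circ h)$ uniformly in $u$ as $k\to\infty$. The lemma follows by compactness in $(w,Q)$.
\end{proof}

It is essential that the exponent in the next lemma does not depend on the degree of the hypersurface.

\begin{lemma}\label{lem:count}
There is $c=c(f,m)>0$ with the following property. Let $\dist(w,J)\leq1$, and let $W\subset\C^{m-1}$ be a hypersurface of degree at most $R$. The number of branches $g$ of level $k$ on $\D(w,1/R)$ with $\dist(j_wg,W)\leq\rho$ is at most $C(f,m,R)\,d^k(\rho+e^{-k})^c$.
\end{lemma}

\begin{proof}
Let $g_i$ be the branches along a random backward orbit $(w_i)$ of $w$. Put $x^{(i)}=j_wg_i$ and $x=x^{(k)}=(x',x_m)$. We only count orbits for which $g_k$ is univalent on $\D(w,1/R)$. Then $|x|\leq C$ and $|g_i'(w)|\geq\lambda_0^{-i}$. Below, $C$ may depend on $R$, but the exponents $c$ do not.

\emph{Step 1.} Discard the branches of level $i$ whose image contains a critical value. For the others, let $\vartheta_i$ be $|g_i'(w)|$ divided by the distance from $w_i$ to the critical values. Koebe's estimates give $\vartheta_i\leq C$ and $|x^{(i+1)}-x^{(i)}|\leq C\vartheta_i$.

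The discs $\D(w_i,|g_i'(w)|/C)$ are disjoint and stay at distance $\lambda_0^{-i}/C$ from the critical values $v$. Integrating $\sum_v|y-v|^{-2}$ over them gives $\sum\vartheta_i^2\leq Ci$, the sum being over the branches. By Chebyshev's inequality, $|x-x^{(i)}|\leq Cd^{-i/4}$ except with probability $Cd^{-i/4}$.

\emph{Step 2.} Let $i\leq k/3$. Let $Q=x_m-Q_0(x')$ have degree at most $p$ and depend only on the first $i$ steps. We claim that
\begin{equation}\label{eq:lower}
|Q(x)|\geq\lambda_0^{-2im}/C\quad\text{except with probability }Ce^{-c(p)i}.
\end{equation}
At a later step $l$ we have $Q(j_w(u\circ g_l))=Q_l(j_{w_l}u)$, where $\deg Q_l\leq p$ and the coefficient of $x_m$ in $Q_l$ is $g_l'(w)^{m-1}$.

Define an attempt as follows. In boundedly many prescribed steps, the orbit reaches $\frac12\Delta_*$, at step $l$ say. It then follows the element of $\cS_0$ given by Lemma \ref{lem:dense} for $(w_l,Q_l)$. After that it never loses univalence on $\Delta^*$.

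An attempt succeeds with probability bounded below. A failure is detected after a time with an exponential tail, and we then start again. So, except with probability $Ce^{-c(p)i}$, some attempt succeeds with $l\leq2i$. This gives \eqref{eq:lower}.

\emph{Step 3.} We use induction on $m$, the case $m=1$ being empty. Write $W=\{P=0\}$ with $P$ square-free. Choose $b_1\in[2,3]$ and $b_2\in[4,5]$ with $P(x',b_i)\not\equiv0$. Let $W'$ be defined by the product of these two polynomials with the leading coefficient and the discriminant of $P$ in $x_m$. Put $\rho_1=d^{-i/10}$, and fix $p$ with $d^{p/10}>\lambda_0^{2m}$.

By induction and Step 1, except with probability $Ce^{-ci}$ we have $\dist(x',W')\geq3\rho_1$ and $|x-x^{(i)}|\leq\rho_1^2$. Over the ball of radius $2\rho_1$ about $(x^{(i)})'$, the set $W$ then consists of at most $R$ graphs omitting $b_1$ and $b_2$.

Suppose $\dist(x,W)\leq\rho_1^{p+1}$. By Schottky's theorem, the nearest graph is bounded on the ball of radius $\rho_1$. Its Taylor polynomial $Q_0$ of degree $p$ at the center satisfies $|x_m-Q_0(x')|\leq C\rho_1^p$. For large $i$, \eqref{eq:lower} shows that this has probability at most $Ce^{-ci}$. Since $i\leq k/3$ is arbitrary, the lemma follows.
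\end{proof}

\section{Approximate Symmetries of Julia Sets}\label{sec:sym}

\begin{lemma}\label{lem:zoom}
Let $S\subset J$ have positive measure. There are $C$ and $\epsilon(\rho)\to0$ such that, for each small $\rho$ and each Borel set $Z$, some branch $h$ on $2\Delta_*$ satisfies $\rho/C\leq|h'|\leq C\rho$ and
$$\mu\bigl(\Delta_*\setminus h^{-1}(S\setminus Z)\bigr)\leq\epsilon(\rho)+C\mu(Z).$$
\end{lemma}

\begin{proof}
Stop each backward orbit that is univalent on $\Delta^*$ when the derivative at the center first drops below $\rho$. The resulting branches $h$, of levels $k$, satisfy $|h'|\asymp\rho$ on $2\Delta_*$ and $\sum d^{-k}\geq1/2$.

The pieces $h(\Delta_*)$ have bounded overlap. Indeed, suppose two of them meet, with levels $k<\tilde k$. Then $f^k\circ\tilde h$ is a branch with derivative $\asymp1$, so $\tilde k-k$ is bounded. The union of the pieces therefore has measure at least a constant $c_0>0$.

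By exactness, there are a compact set $S'$ with $\mu(S')>1-c_0/2$ and a locally univalent inverse $h_0$ of some $f^l$ near $S'$ such that $h_0(S')\subset S$. The pieces meeting $S'$ have total measure at least $c_0/2$ and lie within $C\rho$ of $S'$. Their parts outside $S'\setminus h_0^{-1}(Z)$ have total measure $o(1)+O(\mu(Z))$. Take $h_0\circ h$ for the best piece.
\end{proof}

\begin{lemma}\label{lem:isolate}
Let $B_k\neq\id$ be holomorphic maps converging locally uniformly to the identity on a domain. Let $S\subset J$ be a compact subset of the domain with $\mu(S)>0$, and put $M_k=-\log\max_S|B_k-\id|$. Then $M_k^{-1}\log\dist(B_k(\xi),J)$ does not tend to $-\infty$ in measure on $S$.
\end{lemma}

\begin{proof}
Suppose it does, and put $b_k=B_k-\id$. Near $S$, the subharmonic functions $M_k^{-1}\log|b_k|$ are negative, and their maximum on $S$ is $-1$. So their Riesz masses and harmonic parts are bounded near $S$. Thus $b_k$ has $O(M_k)$ zeros there, and $\int_S\bigl|\log|b_k|\bigr|\,d\mu=O(M_k)$.

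Outside a set of measure $o(1)$, the points $\xi\in S$ therefore satisfy $\dist(B_k(\xi),J)=o(|b_k(\xi)|)$ and lie at distance at least $M_k^{-2/\alpha}$ from the zeros. Apply Lemma \ref{lem:zoom} with $\rho_k=M_k^{-2-2/\alpha}$. On the image of the resulting branch, $b_k=\tau_k(1+o(1))$ for a constant $\tau_k=o(\rho_k)$.

Fix a large $R$. Apply the lemma again, to $J\cap\Delta_*$ at scale $R|\tau_k|/\rho_k$, and compose the two branches. We get $h_k$ with $|h_k'|\asymp R|\tau_k|$, with constants independent of $R$, such that $\dist(h_k(\xi)+\tau_k,J)=o(\tau_k)$ for $\xi\in\Delta_*$ outside a set of measure $o(1)$. A limit $H_R$ of translates of $h_k/(R\tau_k)$ satisfies
$$H_R(J\cap\Delta_*)+1/R\subset H_R(J\cap2\Delta_*).$$
Let $R\to\infty$. In a limiting univalent coordinate $H$, the set $J\cap\Delta_*$ is locally invariant under translations to the right. As $J$ is nowhere dense, every smooth arc in it is horizontal in this coordinate.

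Let a repelling periodic point have multiplier $\lambda$, and write it as $f^l(x)$ with $x\in\Delta_*$. The local inverse fixing it lifts to a germ that fixes $x$ and preserves $J$. The derivative of this germ is a root of $1/\lambda$. It sends a horizontal arc at $x$ to a horizontal arc, so $\lambda$ is real.

By \cite[Theorem 1]{EvS}, a polynomial whose repelling multipliers are all real has its Julia set in a circle or a line. Since $J$ contains an arc, it is a circle or a segment. So $f$ is not disintegrated, a contradiction.
\end{proof}

\begin{lemma}\label{lem:rigid}
Let $f,g$ be disintegrated and let $\sigma$ be univalent on a domain. If $\sigma^*\mu_g$ and $\mu_f$ are not mutually singular there, the graph of $\sigma$ lies on a special curve.
\end{lemma}

\begin{proof}
Choose $\xi$ such that Lemma \ref{lem:regular} holds at $\xi$ and at $\sigma(\xi)$, and such that
$$|\sigma^*\mu_g-c\mu_f|(\D(\xi,\rho))=o(\mu_f(\D(\xi,\rho)))$$
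for some $c>0$. There are arbitrarily small scales that are regular at both points with one constant. Along them, maps $\sigma_k=g^{b_k}\circ\sigma\circ f^{-a_k}$ converge to a univalent $\sigma_\infty$ on a disc meeting $J_f$.

On this disc, $\sigma_k^*\mu_g-c_k\mu_f$ has total variation $o(c_k)$ for some $c_k>0$. So $\sigma_\infty^*\mu_g$ is proportional to $\mu_f$, and Lemma \ref{lem:special}(a) applies to $\sigma_\infty$. Moreover, $\sigma_\infty^{-1}\sigma_k$ sends all but $o(1)$ of $\mu_f$ into $J_f$. By Lemma \ref{lem:isolate}, $\sigma_k=\sigma_\infty$ for some $k$. We conclude by Lemma \ref{lem:special}(b).
\end{proof}

\section{A Random Point of the Curve}\label{sec:random}

Run Brownian motion on $U$ from a point of $X$ where no element of $F_0^*$ has a zero or a pole. Put $r_j=\dist(y_j,J_j)$. The \emph{depth} of $y_j$ is the maximum so far of $\log^+(1/r_j)$.

Each $y_j$ is a time-changed planar Brownian motion. It stays bounded, because $G_j(y_j)$ is a positive local martingale. The motion on $U$ is transient and $U\to\prod\Omega_j$ is proper, so some depth tends to infinity. After the lifetime of the motion, continue each $y_j$ by an independent Brownian motion until it hits $J_j$, at a point $\xi_j$.

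Our objects will depend on an integer $N$. We take the ultraproduct over $N$ along a non-principal ultrafilter, with its Loeb probability measure \cite{Cut}. This measure is countably additive and satisfies Fubini's theorem. \emph{Standard} means independent of $N$. The notation $O(\cdot)$ and $\asymp$ refers to standard constants, which may depend on the sample, and $o(1)$ means infinitesimal. In particular, a tight family of random variables is almost surely $O(1)$.

Let $T$ be infinitely large. The following hold almost surely.
\begin{itemize}
\item[(B1)] After a stopping time at which $r_j=r$, the path $y_j$ has diameter $O(r)$ and quadratic variation $O(r^2)$. The same applies to the Brownian motion $f_j^a(y_j)$. If the latter is not infinitely near $J_j$ at that time, the conditional law of $f_j^a(\xi_j)$ is $O(\mu_j)$.
\item[(B2)] In the clock $|dy_j|^2/r_j^2$, the time spent in $e^{-i-1}\leq r_j\leq e^{-i}$ has second moment bounded uniformly in $i\geq0$ and in the past. The time spent in $r_j\geq1$ is $O(1)$.
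\item[(B3)] Let $\varphi$ be meromorphic on $U$, with $\log|\varphi|=O(T)$ at some stopping time. As long as $\log|\varphi|\leq O(T)$, we also have $\log|\varphi|\geq-O(T)$, and its quadratic variation is $O(T^2)$. The lower bound also holds with $o(T)$ throughout.
\end{itemize}
Indeed, by uniform perfectness a path at distance $r$ from $J$ hits $J$ within Euclidean time $r^2$ with probability bounded below. With Harnack's inequality this gives (B1) and (B2). For (B3), $\log|\varphi|$ is a time-changed linear Brownian motion.

By Cauchy's estimates, $|\eta_j^{(k)}(y_j)|=O(r_j^{-k-1})$. So while all depths are $O(T)$, we have $\log|\varphi|=O(T)$ for every $\varphi\in F_0^*$.

\subsection{Choice of the scale}
For $i,j$ in a block $B$, the ratio $c_{ij}=\phi(y_j)/\phi(y_i)$ is constant on $X$. Let $\varepsilon_B(b)$ be the largest distance from a $c_{ij}$ to the set of $qd^b$th roots of unity, with $d$ and $q$ attached to the polynomial of the block. A null block has at least two elements, and no pair lies on a special curve. So $\varepsilon_B(b)>0$ for null $B$. The next lemma is needed because the $c_{ij}$ may be extremely well approximated by roots of unity.

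\begin{lemma}\label{lem:scale}
After renumbering, there are $T=T(N)\geq N$ and a standard $\epsilon_0>0$ such that:
\begin{itemize}
\item[(a)] with positive probability, $y_1$ reaches depth $\epsilon_0T$ at a time when all depths are $O(T)$;
\item[(b)] if the block $B$ of $1$ is null, then $\varepsilon_B(b)\geq e^{-T}$ for $b\leq T/(2d_1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $T_B=\max(N,-\log\varepsilon_B(N))$ for null blocks, and $T_B=N$ for the others. Stop when some $y_j$ reaches the depth $T_B$ of its block. Among the blocks having a member whose depth is not $o(T_B)$, choose one with $T_B$ largest. With positive probability this is a fixed block, in which a fixed index $1$ has depth at least $2\epsilon_0T_B$. Let $T$ be this $T_B$.

For $b\leq N$, (b) holds because $\varepsilon_B$ is non-increasing. If $N<b\leq T/(2d_1)$, then $\varepsilon_B(N)=e^{-T}$. This is much smaller than the spacing of the $qd_1^b$th roots of unity, so $\varepsilon_B(b)=\varepsilon_B(N)$.

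Let $\mathcal N$ consist of the blocks with $T=o(T_B)$. They are null, and their members have depth $o(T_B)$. All other depths are $O(T)$. We claim that the generators of $F_{\mathcal N}$ are at most $e^{O(T)}$ until we stop. Only the $d^ky_j/dy_i^k$ with $i,j\in B\in\mathcal N$ need an argument. Here $|c_{ij}|=1$, so $G(y_i)=G(y_j)$.

Until $G(y_i)$ first equals $d^{-2N}$, the depths of $y_i,y_j$ are $O(N)$. The claim then follows from $dy_j/dy_i=\eta(y_i)/\eta(y_j)$ and (B3).

Afterwards $G(y_i)\leq d^{-N}$ almost surely. So the derivatives of $f^N$ at $y_i$ and $y_j$ are at most $e^{O(N)}$. The function $(f^N)'(y_j)=d^N\eta(y_j)/\eta(f^N(y_j))$ is at least $e^{-O(N)}$ at the start of this period, and hence throughout it by (B3). On $X$ we have
$$f^N(y_j)=\ell\circ f^N\circ\Phi(y_i),$$
where $\ell$ preserves $J$ and $\Phi$ is the flow of $\eta^{-1}\partial_y$ for a complex time $O(e^{-T_B})$. Along the path, $r_i$ and $|\eta(y_i)|$ are at least $e^{-o(T_B)}$. So $\Phi$ is within $e^{-T_B/2}$ of the identity on a disc of radius $e^{-o(T_B)}$ about $y_i$, and the identity continues along the path. Differentiating it proves the claim.

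By Lemma \ref{lem:null}(b) and (B3), $|dy_j/dy_1|\geq e^{-O(T)}$ until we stop. Suppose the depth of $y_j$ is not $O(T)$ when $y_1$ reaches depth $\epsilon_0T$. By (B1), the remaining quadratic variation of $y_j$ is below $e^{-MT}$ for every standard $M$. The same then holds for $y_1$ until we stop. So $y_1$ cannot reach depth $2\epsilon_0T$. This proves (a).
\end{proof}

From now on, time is measured by the clock $|dy_1|^2/r_1^2$. To halve $r_1$ the path must leave $\D(y_1,r_1/2)$. So, by the law of large numbers, the depth of $y_1$ grows at most linearly on the scale $T$. Since $|\eta|\leq2G/r$, the process $\log G_1(y_1)$ is a Brownian motion with drift run at bounded speed. Hence for a small standard $\epsilon>0$, almost surely the depth of $y_1$ is below $\epsilon_0T$ on $[0,\epsilon T]$, and
\begin{equation}\label{eq:green}
G_1(y_1)\geq d_1^{-T/(3d_1)}\quad\text{on }[0,\epsilon T].
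\end{equation}

Choose $\tau$ uniformly in $[0,\epsilon T]$, independently of the path. We work on the event that the motion is alive at time $\tau$ with all depths $O(T)$. This event has positive probability and is determined by the past. Functions are evaluated at time $\tau$ unless we say otherwise. We use two more facts.
\begin{itemize}
\item[(B4)] Given the past, $\zeta=(\xi_1-y_1)/r_1$ is almost surely $O(1)$ and not infinitely near any prescribed point. Indeed, planar Brownian motion does not hit points.
\item[(B5)] Almost every sample in an event returns to it when $\tau$ is replaced by $\tau+\delta T$, for arbitrarily small rational $\delta$ of either sign. Indeed, the samples that do not return for $0<\delta<\delta_0$ form a set with infinitely many disjoint translates.
\end{itemize}

\subsection{A valued field}
Let $\K$ be Robinson's asymptotic field. It consists of the numbers of modulus at most $e^{O(T)}$, modulo those that are below $e^{-MT}$ for every standard $M$. Its absolute value $\|a\|$ is the standard part of $|a|^{1/T}$. It is non-archimedean, algebraically closed and spherically complete, and its residue field $\tilde\K$ has characteristic zero. If a holomorphic function is bounded by $e^{O(T)}$ on $\D(x,r)$, then by Cauchy's estimates its Taylor series converges to it in $\K$ for $\|y-x\|<\|r\|$.

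In the rest of this section, primes on elements of $F_0$ denote $d/dy_1$. We put $\nu_j=y_j''/y_j'$. A scale is \emph{regular} if it is $R$-regular for some standard $R$.

\begin{lemma}\label{lem:typical}
Almost surely, the following hold for all $\varphi\in F_0$ and all $j$.
\begin{itemize}
\item[(a)] $\|r_1\varphi'\|\leq\|\varphi\|$ and $\|r_1y_j'\|\leq\|r_j\|$.
\item[(b)] For small rational $\delta>0$, $e^{-C\delta}\leq\|r_1(\tau+\delta T)/r_1(\tau)\|<1$.
\item[(c)] Given $c>0$ and $k\in\{0,1\}$, there is $\delta>0$ such that on $[\tau,\tau+\delta T]$ the function $\varphi$ differs from its Taylor polynomial of degree $k$ in $y_1$, taken at time $\tau$, by at most $e^{cT}|r_1^{k+1}\varphi^{(k+1)}|(\tau)$.
\item[(d)] Every interval $[e^{-\beta T},e^{-\alpha T}]$ with standard $0<\alpha<\beta$ contains a regular scale at $\xi_j$. The scale $r_1$ is regular at $\xi_1$. If $\|r_1\nu_j\|<1$ and $\|r_j\|<1$, then $|y_j'|r_1$ is regular at $\xi_j$.
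\end{itemize}
\end{lemma}

\begin{proof}
By (B3) and (B2), the time integrals of $|r_1\varphi'/\varphi|^2$ and $|r_1y_j'/r_j|^2$ are $O(T^2)$. Markov's inequality gives (a).

The lower bound in (b) is the linear growth of the depth. For the upper bound, (B2) shows that the expected time spent in $\epsilon'T$ consecutive scales is $O(\epsilon'T)$, and $\epsilon'$ is arbitrary.

For (c), (B3) shows that $\log|\varphi^{(k+1)}|$ makes only $O(1)$ successive moves of size $cT/4$. So for almost every $\tau$ it varies by at most $cT/2$ on some $[\tau,\tau+\delta T]$. On this interval $r_1=O(r_1(\tau))$. This bounds the quadratic variation of $\varphi^{(k)}$, and the maximal inequality gives the case $k=0$. A second application, to $\varphi-\varphi'(\tau)y_1$, gives the case $k=1$.

The law of $\xi_j$ is $O(\mu_j)$. By Lemma \ref{lem:regular}, for large $R$ all but $\epsilon'T$ of the scales $e^{-i}$, $i\leq MT$, are $R$-regular at $\xi_j$. This gives the first assertion of (d). By (B2) and the Cauchy--Schwarz inequality, $r_1$ spends time $O(\sqrt{\epsilon'}\,T)$ in any set of $\epsilon'T$ scales, even a set that depends on the path. This gives the second. If $\|r_1\nu_j\|<1$, then by (c) we have $y_j'(\tau)\sim y_j'(\tau^*)$ for some rational multiple $\tau^*$ of $T$. There are countably many such $\tau^*$, so the same argument gives the third.
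\end{proof}

For $\varphi\in F_0$ put $\hat\varphi=\sum_k\varphi^{(k)}r_1^ks^k/k!\in\K[[s]]$. By (a), this is a field embedding of $F_0$ into the ring of series with bounded coefficients. The Gauss norm of $\hat\varphi$ is $\|\varphi\|$.

\begin{lemma}\label{lem:transc}
Almost surely, if $\|r_1\nu_j\|=1$, then the reduction $Y_j\in\tilde\K[[s]]$ of $(\hat y_j-y_j)/(r_1y_j')$ is transcendental over $\tilde\K(s)$.
\end{lemma}

\begin{proof}
Let $v(h)$ be a non-constant algebraic power series over a field, with irreducible equation $\sum Q_i(h)v^i=0$. Let $\beta(v)$ be the mean of the roots of the product of the non-zero $Q_i$. It lies in the field of coefficients and is unchanged by extension of that field.

Suppose that $v=dY_j/ds$ is algebraic, and put $\omega=(dv/ds)/v\neq0$. The series $\sum_ky_j^{(k+1)}h^k/(k!\,y_j'\nu_j^k)$ has coefficients in the valuation ring of $F_0$. Embed the residue field of $F_0$ in $\tilde\K((s))$ by $\varphi\mapsto\hat\varphi$. The series then reduces to $v(s+h/\omega)/v(s)$, whose invariant $\beta$ is $(\beta(v)-s)\omega$.

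This element therefore lifts to $F_0$. Dividing a lift by $-\nu_j$, we get $b\in F_0$ such that $\hat b/r_1$ reduces to $s-\beta(v)$. Thus $\|b\|\leq\|r_1\|$ and $\|b'-1\|<1$.

By Lemma \ref{lem:typical}(c), the variation of $y_1-b$ on some $[\tau,\tau+\delta T]$ has norm less than $\|r_1(\tau)\|$. By (B5), we may assume that $\|b\|\leq\|r_1\|$ also holds at time $\tau+\delta T$. Then (B1) and Lemma \ref{lem:typical}(b) give $\|\xi_1-y_1+b\|<\|r_1\|$ at time $\tau$. By (B4) this has probability zero.
\end{proof}

By (B1), $\|r_j\|\leq1$ is non-increasing along rational shifts of time. Call $j$ \emph{slow} if $\|r_j(\tau-\delta T)\|=\|r_j(\tau)\|$ for some rational $\delta>0$. Call $j$ \emph{tied} if it is not slow and $\|r_1\nu_j\|<1$. Both properties are determined by the past. The index $1$ is tied. Put $A_j(y)=y_j+y_j'(y-y_1)$, with coefficients taken at time $\tau$.

\begin{lemma}\label{lem:match}
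Almost surely the following hold. Let $a$ be an exponent for the regular scale $r_1$ at $\xi_1$. Then $f_1^a(y_1)$ is not infinitely near $J_1$. If $j$ is tied, then $f_j=f_1=f$. Moreover, there are $b=O(T)$, $c>0$ and a standard univalent branch $\sigma$ of a special curve for $(f,f)$ such that
$$f^b\circ A_j=\sigma\circ f^a+O(e^{-cT})\quad\text{on }\D(\xi_1,cr_1).$$
\end{lemma}

\begin{proof}
Let $j$ be tied. By Lemma \ref{lem:typical}(c), we have $|y_j-A_j(y_1)|\leq e^{-cT}|y_j'r_1|(\tau)$ on some $[\tau,\tau+\delta T]$. By (B5), we may assume that $j$ is not slow at the end of this interval.

On the second half of the interval, $y_j$ stays within $e^{-c'T}|y_j'r_1|(\tau)$ of $A_j(\xi_1)$ for some $c'>0$, while $r_j$ drops by an exponential factor. So $r_j$ itself is $O(e^{-c'T}|y_j'r_1|(\tau))$ there, and (B1) gives
\begin{equation}\label{eq:ends}
\|\xi_j-A_j(\xi_1)\|<\|y_j'r_1\|.
\end{equation}

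By Lemma \ref{lem:typical}(d), there are a disc $\Delta\ni\zeta$ with rational center and radius, and an exponent $b$, such that
$$\Phi(Z)=f_1^a(y_1+r_1Z),\qquad\Phi_j(Z)=f_j^b(A_j(y_1+r_1Z))$$
are univalent and bounded on $3\Delta$, with derivatives $\asymp1$. Two exponents that work for the same disc differ by $O(1)$, since branches shrink. So, given the past, only countably many triples $(\Delta,a,b)$ occur. Fix the past, and fix a triple that occurs with positive conditional probability.

If $f_1^a(y_1)$ were infinitely near $J_1$, then by (B1) the point $\Phi(\zeta)=f_1^a(\xi_1)$ would be infinitely near $f_1^a(y_1)$. This contradicts (B4). By \eqref{eq:ends}, the same argument applies to $f_j^b(y_j)$. So $f_1^a(\xi_1)$ and $f_j^b(\xi_j)$ have conditional laws $O(\mu_1)$ and $O(\mu_j)$.

Put $\sigma_N=\Phi_j\circ\Phi^{-1}$, and let $\sigma$ and $\Phi^\circ$ be the standard parts of $\sigma_N$ and $\Phi$. By \eqref{eq:ends}, $\sigma^*\mu_j$ and $\mu_1$ are not mutually singular. Lemma \ref{lem:rigid} shows that $\sigma$ is a branch of a special curve, and (N1) gives $f_j=f_1$.

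By (B1), the rescaled path stops, up to an infinitesimal, when it first comes infinitely near the rescaled Julia set. So with positive probability it first visits a standard disc in $\Delta$ at positive distance from that set. From there, its image under $\Phi$ hits $J$ before leaving $\Phi^\circ(\Delta)$ with positive probability. By Harnack's inequality, the law of this hitting point dominates a standard non-zero measure that is absolutely continuous with respect to $\mu$.

Hence there is a standard compact $S\subset J\cap\Phi^\circ(\Delta)$ with $\mu(S)>0$ such that, by \eqref{eq:ends}, $\|\dist(\sigma_N(\xi),J)\|<1$ for Loeb-almost every $\xi\in S$. If $-\log\max_S|\sigma^{-1}\sigma_N-\id|$ were $o(T)$, a subsequence would contradict Lemma \ref{lem:isolate}. So $\sigma_N-\sigma$ is exponentially small on $S$. As $S$ is not polar, the two-constants theorem gives the same conclusion on compact subsets of $\Phi^\circ(2\Delta)$.
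\end{proof}

\section{Proof of Theorem \ref{thm:main1}}\label{sec:proof}

\begin{lemma}\label{lem:der}
Let $\mathbb L$ be a spherically complete, algebraically closed non-archimedean field of residue characteristic zero. Let $E$ be a subfield, and suppose that $x\in\mathbb L$ is not in the closure of the algebraic closure $\bar E$. Then $\mathbb L$ has a derivation $D$ with $D|_E=0$, $Dx=1$ and $\|Da\|\leq C\|a\|$ for all $a$.
\end{lemma}

\begin{proof}
Put $C=1/\dist(x,\bar E)$. The derivation $d/dx$ of $\bar E(x)$ satisfies the bound, as one checks on linear factors. Extend it, with the same bound, to a maximal subfield $E'$. This subfield is closed.

If $E'$ is not algebraically closed, it has a proper extension $E'(y)$ of one of two kinds. Either the extension is unramified and $y$ lifts a generator of the residue extension, or it is totally ramified and $y$ is a radical. In both cases the powers of $y$ form an orthogonal basis and $\|Dy\|\leq C\|y\|$. So the bound extends, contradicting maximality.

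Finally, suppose $y\notin E'$. The balls $\|z-Da\|\leq C\|y-a\|$, for $a\in E'$, meet pairwise. Taking $Dy$ in their intersection extends the bound to $E'(y)$. Hence $E'=\mathbb L$.
\end{proof}

We now derive a contradiction from \eqref{eq:rel}. Write $f=f_1$ and $d=d_1$, and put $m=n2^n(p+1)+1$. Take a sample with all the almost sure properties above, at time $\tau$ and at its rational shifts. Let $I$ be the set of tied indices.

\subsection*{Step 1: local coordinates}
There is $c>0$ such that, for all $j\in I$, Lemma \ref{lem:match} holds with $c$, we have $\|r_1\nu_j\|\leq e^{-c}$, and on $[\tau,\tau+cT]$ we have
$$|y_j-A_j(y_1)|\leq e^{-cT}|y_j'r_1|(\tau),\qquad|y_j'-y_j'(\tau)|\leq e^{-cT}|y_j'(\tau)|.$$
By (B5), the same statements hold, with the same $c$ and $I$, at an earlier time $\tau_0=\tau-\delta T$. We take $\delta<c$ so small that $\|r_1(\tau)/r_1(\tau_0)\|>e^{-c}$, and that $\|r_j(\tau_0)\|=\|r_j(\tau)\|$ for all slow $j$.

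Apply Lemma \ref{lem:match} at time $\tau_0$, and put $\Xi=f^a(\xi_1)$. Let $\Lambda_1$ be the branch of $f^{-a}$ sending $\Xi$ to $\xi_1$. For the other $j\in I$, let $\Lambda_j=f^{-b}\circ\sigma$, using the branch that takes its values near $A_j(\xi_1)$. These maps are univalent on a standard disc about $\Xi$. The estimates above and Lemma \ref{lem:typical}(a) give, in the Gauss norm,
\begin{equation}\label{eq:close}
\|\Lambda_j^{-1}(\hat y_j)-\Lambda_1^{-1}(\hat y_1)\|\leq e^{-c}\qquad(j\in I).
\end{equation}
Here the hats are taken at time $\tau$.

Let $\gamma>0$ be a small rational number. For $j=1$ and for $j\notin I$, define $\Gamma_j$ as follows. If $\|r_j\|=1$, then $j$ is slow, and we put $\Gamma_j=\id$. Otherwise choose a regular scale $\rho_j$ at $\xi_j$ with
$$\|r_j\|<\|\rho_j\|<\min(1,e^\gamma\|r_j\|),$$
and let $\Gamma_j$ be the inverse of the corresponding iterate on $\D(\xi_j,\rho_j)$.

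For small $\gamma$ we have $\Gamma_1=\Lambda_1\circ g$, where $g$ is a branch of some level $k=O(T)$ on a standard disc. Since $\|g'\|=\|\rho_1/r_1(\tau_0)\|$, we have $k\geq\kappa T$ for some $\kappa>0$ independent of $\gamma$. Put $\Gamma_j=\Lambda_j\circ g$ for $j\in I$.

For every $j$, let $w_j=\Gamma_j^{-1}(\hat y_j)\in\K[[s]]$. There are powers $\kappa_j$ of $d_j$ such that
\begin{equation}\label{eq:conj}
\eta_j(\Gamma_j(w))\,\Gamma_j'(w)=\kappa_j\eta_j(w).
\end{equation}
If $j$ is not slow, then $\|w_j-w_j(0)\|<1$ by Lemma \ref{lem:typical}(a). By \eqref{eq:close} and the choice of $\delta$,
\begin{equation}\label{eq:cluster}
\|w_j-w_1\|<\|(dw_1/ds)(0)\|\qquad(j\in I).
\end{equation}

\subsection*{Step 2: the branch $g$ is generic}
For $j=1$ and $j\notin I$, let $x_j$ be a point of the grid $e^{-2\gamma T}\mathbb Z[\sqrt{-1}]$ nearest to $w_j(0)$. Put $x_j=x_1$ for $j\in I$, and let $x_0$ be a grid point nearest to $\Xi$. Since $\|\dist(w_j(0),J_j)\|\geq e^{-\gamma}$, the Taylor series of $\eta_j$ at $x_j$ converges at $w_j(0)$; for $j\in I$ this uses \eqref{eq:cluster}.

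Let $E\subset\K$ be the countable field generated over $k_0$ by:
\begin{itemize}
\item the $x_j$ and the $\kappa_j$;
\item the Taylor coefficients of each $\eta_j$ at $x_j$;
\item those of $\Gamma_j$ at $x_j$, for slow $j$;
\item those of $\Lambda_j$ at $x_0$, for $j\in I$.
\end{itemize}
For slow $j$ with $\|r_j\|<1$, the point $y_j(\tau_0)$ already lies deep inside $\D(\xi_j,\rho_j)$, so it determines the branch $\Gamma_j$. Thus all these generators are determined by the past at time $\tau_0$, by standard data from a countable set, by the grid points, and by boundedly many integers of size $O(T)$. Once the past and the standard data are fixed, at most $e^{(4n+5)\gamma T}$ choices remain.

Given the past at $\tau_0$ and the exponent $a$, the law of $\Xi$ is $O(\mu)$ by Lemma \ref{lem:match} and (B1). The image of a branch of level $k$ has measure at most $d^{-k}$. Let $c_1$ be the exponent of Lemma \ref{lem:count}. For each choice, and each hypersurface over the resulting field $E$, the probability that $j_{x_1}g$ is within $e^{-k}$ of the hypersurface is $O(e^{-c_1\kappa T})$.

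Choose $\gamma<c_1\kappa/(4n+5)$. Then almost surely no coordinate of $j_{x_1}g$ lies in the closure of the algebraic closure of the field generated over $E$ by the preceding coordinates.

Let $\mathfrak D$ be the $\K$-space of bounded derivations of $\K$ over $E$. For $D\in\mathfrak D$, let $g^D$ be obtained by applying $D$ to the Taylor coefficients of $g$ at $x_1$. By Lemma \ref{lem:der}, the values of these derivations on $j_{x_1}g$ span $\K^{m-1}$. So the space
$$\mathcal V=\{g^D/g':D\in\mathfrak D\}$$
has dimension at least $m-1$. Its elements converge on the disc $\|w-x_1\|<1$.

\subsection*{Step 3: a linear functional equation}
Let $D\in\mathfrak D$ act on $\K[[s]]$ coefficientwise. It commutes with $d/ds$. Being bounded, it can be applied termwise to convergent series. Hence
$$D(\eta_j(w_j))=\eta_j'(w_j)\,Dw_j,\qquad D\hat y_j=\Gamma_j'(w_j)\bigl(Dw_j+v_j(w_j)\bigr),$$
where $v_j=\Gamma_j^D/\Gamma_j'$. By the choice of $E$, we have $v_j=0$ for slow $j$, and $v_j=v:=g^D/g'$ for all $j\in I$.

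By \eqref{eq:conj}, $\eta_j(\hat y_j)\,d\hat y_j/ds=\kappa_j\eta_j(w_j)\,dw_j/ds$. Applying $D$ and then differentiating in $s$, we get
$$\theta_{j,k}(D)=-(d/d\hat y_j)^k\bigl(\kappa_j\eta_j(w_j)v_j(w_j)\bigr)\qquad(k\geq1).$$
Since $D$ kills $k_0$, the relation \eqref{eq:rel} gives
\begin{equation}\label{eq:web}
\sum_{j\text{ not slow}}L_j\bigl(\kappa_j\eta_j(w_j)v_j(w_j)\bigr)=0\qquad\text{for all }D\in\mathfrak D.
\end{equation}

Collect the indices $j\in I$ that have the same $w_j$. We claim that the terms with $w_j=w_1$ do not cancel. Let $I_1$ be the set of these indices.

For $j\in I_1$, Lemma \ref{lem:special}(c) gives $f^{b'}(\hat y_j)=\ell(f^{a'}(\hat y_1))$ with $a'=a+O(1)$. So the element $dz_j/dz_1$ of $F_0$ is the constant $d^{a'-b'}$. By (N2), $j$ belongs to the block $B$ of $1$, and $a'=b'$ and $\kappa_j=\kappa_1$. Cancellation would therefore mean that $I_1$ is null. By Lemma \ref{lem:null}(a), we would have $I_1=B$.

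In that case put $b^*=\lfloor T/(2d)\rfloor$. For $j\in B$, the points $f^{a'}(y_j)$ and $\ell(f^{a'}(y_1))$ are bounded and agree up to $e^{-MT}$ for every $M$. This forces $|c_{1j}|=1$. By \eqref{eq:green}, $a'\leq b^*$, and the paths $f^{b^*}(y_j)$ stay near infinity up to time $\tau$. So
$$\phi(f^{b^*}(y_j))/\phi(f^{b^*}(y_1))=c_{1j}^{d^{b^*}}$$
still holds at time $\tau$. The two close points are at distance at least $e^{-O(T)}$ from $J$. Integrating $\eta\,dy$ between them, we find $c_{1j}^{qd^{b^*}}=1+O(e^{-MT})$ for every $M$. This contradicts Lemma \ref{lem:scale}(b), and the claim follows.

\subsection*{Step 4: elimination}
Let $\mathbb L$ be a spherically complete, algebraically closed extension of the ring of bounded series with its Gauss norm. We regard \eqref{eq:web} as a linear relation over $\mathbb L$, of order at most $p$, among the functions $D\mapsto v_j^{(k)}(w_j)$. By Step 3, it involves $w_1$.

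Let $j$ be neither slow nor tied. By Lemma \ref{lem:transc}, the residue of $s$ is transcendental over the residue field of $\K(\hat y_j)$. Lemma \ref{lem:der} gives a bounded derivation $\nabla$ of $\mathbb L$ over $\K(\hat y_j)$ with $\nabla s=1$. Then $\nabla w_j=0$ and $\nabla w_1\neq0$, and
$$\nabla\bigl(v_i^{(k)}(w_i)\bigr)=(\nabla w_i)\,v_i^{(k+1)}(w_i)$$
for every $i$ that is not slow. So Lemma \ref{lem:elim} removes the index $j$ and keeps $w_1$.

Remove all such indices in turn. We obtain a non-trivial linear relation, valid for all $v\in\mathcal V$, among the values $v^{(k)}(w)$. Here $k<2^n(p+1)$, and $w$ runs over the distinct $w_j$ with $j\in I$. Let $e\leq m-1$ be the number of these functionals. They span the same space as the divided differences of orders $0,\ldots,e-1$ at the corresponding repeated nodes.

Make an affine change of the variable $w$ so that $w_1$ reduces to $s$. By \eqref{eq:cluster}, every node reduces to $s$. The elements of $\mathcal V$ now converge on the closed unit disc. By Gaussian elimination, $\mathcal V$ contains $e$ elements of Gauss norm $1$ whose reductions are linearly independent polynomials. The determinant of their divided differences reduces to a non-zero multiple of the Wronskian of these polynomials, so it is not zero. Hence the $e$ functionals are independent on $\mathcal V$.

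This contradiction proves Proposition \ref{prop:forms}, and with it Theorem \ref{thm:main1}.\qed

\section{Proof of Theorem \ref{thm:main2}}

A pair on a special curve is algebraically dependent over $K$. Conversely, suppose there is a dependence over $\mathcal D$. The $u_i$ and the coefficients of the relation lie in a differential field of finite transcendence degree over $K$. The $\psi_{f_i}(u_i)$ are differentially dependent over this field. Hence
\begin{equation}\label{eq:small}
\trdeg_KK\bigl(u_i,\psi_{f_i}^{(k)}(u_i):i\leq n,\ k\leq m\bigr)\leq(n-1)m+O(1).
\end{equation}
All the coefficients lie in a countable algebraically closed subfield, which embeds in $\C$. Extension of constants changes neither transcendence degrees nor whether a pair lies on a special curve. So we may assume $K=\C$.

Let $\mathfrak q$ be the kernel of the map $\C\{x_1,\ldots,x_n\}\to\C[[1/t]]$ sending $x_i$ to $1/u_i$. It is a prime ideal containing no $x_i$. It defines an irreducible analytic germ on which each $x_i$ is non-constant. By R\"uckert's Nullstellensatz, the functions $1/x_i$ and $\psi_{f_i}^{(k)}(1/x_i)$ on this germ satisfy exactly the same algebraic relations as our series. Apply Theorem \ref{thm:main1} on the regular part of the germ, away from the coordinate hyperplanes. By \eqref{eq:small}, some pair lies on a special curve.

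A special curve gives the required semi-conjugacies by \cite[Proposition 2.34]{MS}. Conversely, semi-conjugacies give a dependence with monomial $u_i$ by \cite[Corollary 2.3]{Ngu}. This finishes the proof.\qed

\begin{proof}[Proof of Corollary \ref{cor:phi}]
Take $u_i=\phi_{f_i}(t)$, so that $\psi_i(u_i)=t$. By Lemma \ref{lem:special}(b), the diagonal is special for $(f_i,f_j)$ exactly when $J_i=J_j$. In that case $G_i=G_j$, so $\phi_{f_i}/\phi_{f_j}$ is constant. If the Julia sets are pairwise distinct, Theorem \ref{thm:main1} shows that the $n(m+1)+1$ functions $t$ and $\phi_{f_i}^{(k)}$, $k\leq m$, are algebraically independent.
\end{proof}

\section{An Example}

The arguments in Theorem \ref{thm:main1} need not satisfy any differential equation. For instance, we may substitute the local conjugacy into itself.

\begin{cor}
Let $c\in\C\setminus\{0,-2\}$, and let $\psi\sim t$ be the local conjugacy of $t^2+c$. The iterates $\psi,\psi\circ\psi,\psi\circ\psi\circ\psi,\ldots$ and all their derivatives are algebraically independent over $\C(t)$.
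\end{cor}

\begin{proof}
Put $u_1=t$ and $u_{i+1}=\psi(u_i)$. Suppose $(\psi(u_i),\psi(u_j))$ lies on a special curve, with $i\neq j$. By Lemma \ref{lem:special}(b), $\log|u_j|=\alpha\log|u_i|$, which forces $u_i=u_j$. So an iterate of $\psi$ is the identity. This is impossible, since $\psi\neq t$ is tangent to the identity at infinity.

The field in Theorem \ref{thm:main1} is generated by $t$ and the $n(m+1)$ functions $\psi^{(k)}(u_i)$. These are therefore algebraically independent, and the chain rule gives the corollary.
\end{proof}

\section{Some Related Questions}

\subsection{Values}
Our results concern functions. They do not decide whether $\psi_1(a),\ldots,\psi_n(a)$ are algebraically independent at a given algebraic point $a$, which is \cite[Question 6.1]{Ngu}.

\subsection{Rational maps}
Does Theorem \ref{thm:main1} hold at superattracting fixed points of rational maps with non-smooth basin boundaries? Our proof uses the fact that harmonic measure gives equal weight to all inverse branches. This fails for general rational maps.

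\end{document}
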